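\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbf{R}}
\newcommand{\II}{\mathbf{II}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{The Gamma limit of clamped compressed thin films\\ at the blistering scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A film of thickness $h$ that is clamped and compressed along its boundary has elastic energy of order $h$ per unit thickness \cite{BCDM00,JS,BCDM02}. We find the $\Gamma$-limit at this scaling, starting from three-dimensional nonlinear elasticity, with or without a rigid substrate. The limit is finite exactly on the short maps that take the boundary values. On these it equals a line integral over the boundary, whose density is given by a cell problem and does not depend on the map. In particular, the minimal energy of an isotropic blister is asymptotic to a constant times $h$ times its perimeter. Our recovery sequence adapts the contraction and wrinkling ansatz of \cite{PG}. We cut off an almost optimal boundary layer, contract its edge slightly, extend this edge by a curvature flow in Minkowski space, and absorb the excess length in folds that coarsen towards the interior.
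\end{abstract}

\section{Introduction}

A coat of paint that has come loose from a wall rises into a blister, and the rim of the blister is finely wrinkled. The same happens to many films deposited under compression. This paper is about the elastic energy of such a film when its thickness $h$ is small.

The variational study of blisters began with \cite{OG}, in a scalar model that neglects in-plane displacements. In that model the energy concentrates on folds in the interior \cite{JK}. For the F\"oppl--von K\'arm\'an energy, upper and lower bounds of order $h$ were proved in \cite{BCDM00} and \cite{JS}. They were extended to three-dimensional elasticity in \cite{BCDM02}, and a bonding energy was added in \cite{BCM}. All these bounds have different constants above and below. To our knowledge the $\Gamma$-limit at order $h$ has remained open, as has the question of whether the minimal energy divided by $h$ converges.

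Limiting theories are known at other scalings; see \cite{FJM02,FJM06} for energies of order $h^2$ and smaller. For a sheet with free boundary, the $\Gamma$-limit at order $h^\beta$ with $0<\beta<5/3$ vanishes on short maps \cite{CM}. A von K\'arm\'an version of that construction appears in \cite{Viz}. The closest $\Gamma$-limits for a cascade of wrinkles are those of \cite{BM} and \cite{Mar}, which build on \cite{Bel}. They concern sheets under tension, where the tension fixes the direction of the wrinkles. A blister has no such structure: near its rim the strains and the rotations are of order one.

Our contribution is the $\Gamma$-limit at order $h$ for the three-dimensional problem. The lower bound comes from optimizing the boundary layer by itself, with no requirement that it fit the rest of the film. The difficulty is to show that this requirement costs nothing, although the optimal boundary layer is unknown.

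We take our strategy from Padilla-Garza \cite{PG}, who removes a compatibility condition from the bending theory of prestrained plates. There the plate is contracted slightly, so that the desired strain becomes an excess of length, and this excess is stored in wrinkles of negligible energy. We do the same at the inner edge of the boundary layer. However, our oscillations must bridge all scales between $h$ and $1$, so we need a quantitative bound that is summable over scales. For this reason we replace the convex integration of \cite{LP}, used in \cite{PG}, by piecewise affine isometries, as in \cite{BZ,CM}. The main new estimate, Proposition \ref{prop:fold}, bounds their energy with a constant that stays bounded as the contraction tends to zero.

Section 2 contains the setting and the statements. In Section 3 we prove compactness and the lower bound, and we study the boundary layer. Section 4, the main part of the paper, constructs the recovery sequence. In Section 5 we deduce the asymptotics of the minimal energy and locate the energy of almost minimizers.

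\section{Setting and overview of results}

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary. The film occupies $\Omega\times(0,h)$, and we write $x=(x',x_3)$. Matrices carry the operator norm. We ask two things of the elastic law $W:\R^{3\times3}\to[0,\infty)$:
\begin{itemize}
\item[i)] $C^{-1}\dist^2(F,SO(3))\le W(F)\le C\dist^2(F,SO(3))$;
\item[ii)] $|W(F)-W(F')|\le C(1+|F|+|F'|)\,|F-F'|$.
\end{itemize}
The boundary data are smooth maps $g:\R^2\to\R^3$ and $b:\partial\Omega\to\R^3$. They are compressive, in the sense that $\sup|\nabla g|<1$. A deformation $u\in W^{1,2}(\Omega\times(0,h),\R^3)$ is \emph{admissible} if
\begin{equation}\label{bc}
u(x',x_3)=g(x')+x_3b(x')\qquad\text{for }x'\in\partial\Omega .
\end{equation}
We treat at the same time the \emph{substrate case}. There we assume that $g_3=0$ and that $b_3$ is a nonnegative constant, and we add the constraint $u_3\ge0$ to this and to every other minimization problem below. The classical blister is the substrate case with
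\begin{equation}\label{blister}
g(x')=((1-\delta)x',0),\qquad b=e_3,\qquad 0<\delta<1 .
\end{equation}
The energy per unit thickness is
\begin{equation}
\mathcal E^h(u)=\frac1h\int_{\Omega\times(0,h)}W(\nabla u)\,dx .
\end{equation}

Fix $x'\in\partial\Omega$. Let $R\in SO(3)$ fix $e_3$ and map $e_2$ to the inner normal at $x'$. Let $a$ be the derivative of $g$ at $x'$ in the tangent direction $Re_1$. For $L,D>0$ consider the cell problem
\begin{equation}\label{cell}
\mu(x';L,D)=\inf\Big\{\int_{(0,L)\times(0,D)\times(0,1)}W(\nabla v\,R^T)\ :\ v(s,0,x_3)=sa+x_3b(x')\Big\}.
\end{equation}
Only one face of the cell is clamped. Set
\begin{equation}
\psi_D(x')=\sup_{L>0}\frac{\mu(x';L,D)}{L},\qquad \psi=\sup_{D>0}\psi_D,\qquad
\Psi_D=\int_{\partial\Omega}\psi_D\,d\mathcal H^1,\qquad \Psi=\int_{\partial\Omega}\psi\,d\mathcal H^1 .
\end{equation}
Let $\mathcal S$ be the set of $y\in W^{1,\infty}(\Omega,\R^3)$ with $\nabla y^T\nabla y\le\Id$ almost everywhere and $y=g$ on $\partial\Omega$. In the substrate case we also require $y_3\ge0$. The limit functional is
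\begin{equation}
\mathcal I(y)=\begin{cases}\Psi&\text{if }y\in\mathcal S,\\ \infty&\text{otherwise.}\end{cases}
\end{equation}

For isotropic compression, the result of \cite{BCDM02} is that $ch\le\inf\mathcal E^h\le Ch$. We prove that $h^{-1}\mathcal E^h$ $\Gamma$-converges to $\mathcal I$. This is split into three statements:
\begin{itemize}
\item compactness and a lower bound (Theorem \ref{thm:lower});
\item the exact asymptotics for a boundary layer of depth $Dh$ with a free inner edge (Proposition \ref{prop:layer});
\item an upper bound for the whole film (Theorem \ref{thm:upper}).
\end{itemize}
Given deformations $u^h$, we write $y^h(x',x_3)=u^h(x',hx_3)$. Maps on $\Omega$ are identified with maps on $\Omega\times(0,1)$ that do not depend on $x_3$.

\begin{theorem}\label{thm:lower}
Let $u^h$ be admissible, with $\mathcal E^h(u^h)\le Ch$ along a sequence $h\to0$.
\begin{itemize}
\item[i)] Compactness. A subsequence of $y^h$ converges weakly in $W^{1,2}(\Omega\times(0,1),\R^3)$ to some $y\in\mathcal S$.
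\item[ii)] Lower bound. We have $\liminf h^{-1}\mathcal E^h(u^h)\ge\mathcal I(y)$.
\end{itemize}
\end{theorem}

Let $\Psi^h_D$ be the infimum of $h^{-2}\int W(\nabla u)$ among deformations of the layer $\{x'\in\Omega:\dist(x',\partial\Omega)<Dh\}\times(0,h)$ that satisfy \eqref{bc}. The next statement needs only standard arguments from homogenization.

\begin{proposition}\label{prop:layer}
For every $D\ge1$ we have $\Psi_D^h\to\Psi_D$ as $h\to0$.
\end{proposition}

Our main result says that the rest of the film can be attached at no cost, with any prescribed macroscopic shape.

\begin{theorem}\label{thm:upper}
The density $\psi$ is positive and bounded. For every $y\in\mathcal S$ there are admissible $u^h$ such that $y^h\rightharpoonup y$ in $W^{1,2}(\Omega\times(0,1),\R^3)$ and
\begin{equation}
\lim_{h\to0}\frac1h\mathcal E^h(u^h)=\mathcal I(y).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
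We have $\inf\mathcal E^h=\Psi h+o(h)$. If $u^h$ is admissible and $h^{-1}\mathcal E^h(u^h)\to\Psi$, then the measures $\nu^h=\big(h^{-2}\int_0^hW(\nabla u^h)\,dx_3\big)dx'$ satisfy
\begin{equation}\label{conc}
\nu^h\overset{*}{\rightharpoonup}\psi\,\mathcal H^1|_{\partial\Omega},\qquad
\lim_{D\to\infty}\limsup_{h\to0}\nu^h\big(\{\dist(\cdot,\partial\Omega)>Dh\}\big)=0 .
\end{equation}
If $W$ is frame indifferent and isotropic and the data are \eqref{blister}, then
\begin{equation}\label{perimeter}
\inf\mathcal E^h=\psi_0\,\mathcal H^1(\partial\Omega)\,h+o(h),
\end{equation}
where $\psi_0\in(0,\infty)$ depends on $W$ and $\delta$ but not on $\Omega$.
\end{corollary}

Thus, in contrast with the scalar model, the energy at order $h$ does not select a shape for the blister. We do not evaluate the cell problem. We also make no claim about the F\"oppl--von K\'arm\'an functional, since our proof uses the control of $\nabla u$ given by hypothesis i).

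We will use the rigidity estimate of \cite{FJM02}. If $U\subset\R^3$ is a bounded Lipschitz domain and $u\in W^{1,2}(U,\R^3)$, then there is a rigid motion $A(x)=Qx+c$, with $Q\in SO(3)$, such that
\begin{equation}\label{rigidity}
\|u-A\|_{W^{1,2}(U)}^2\le C(U)\int_U\dist^2(\nabla u,SO(3)) .
\end{equation}

\section{Proofs of Theorem 1 and Proposition 2}

\subsection{Compactness}

Hypothesis i) and \eqref{bc} bound $y^h$ in $W^{1,2}$, and they give $\|\partial_3y^h\|_{L^2}\le Ch$. So a subsequence converges weakly to a map $y(x')$ with trace $g$. The constraint $y_3\ge0$ passes to the limit. The function $(|F|-1)_+^2$ is convex on $\R^{3\times2}$, and its integral along $(\partial_1y^h,\partial_2y^h)$ is at most $C\mathcal E^h(u^h)\to0$. Hence $|\nabla y|\le1$ and $y\in\mathcal S$.

\subsection{The boundary layer (Proposition 2)}

From here on we measure lengths in units of $h$. The midplane becomes $\Omega_h=h^{-1}\Omega$, and $u^h$ becomes $u(x)=h^{-1}u^h(hx)$. For $U\subset\R^2$ we put
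\[
E(u;U)=\int_{U\times(0,1)}W(\nabla u),\qquad
E_0(u;U)=\int_{U\times(0,1)}\dist^2(\nabla u,SO(3)),\qquad
\bar u=\int_0^1u\,dx_3 .
\]
Then $h^{-1}\mathcal E^h(u^h)=hE(u;\Omega_h)$, and $E$ is comparable to $E_0$.

We write the proofs for connected $\partial\Omega$. In general each construction is done near each component. Let $P=h^{-1}\mathcal H^1(\partial\Omega)$. Near $\partial\Omega_h$ we use the arclength $s\in\R/P\mathbf Z$ and the signed distance $t$, positive inside, as positively oriented coordinates. The boundary values become
\[
v_0(s,x_3)=g_h(s)+x_3b_h(s),\qquad |g_h''|+|b_h'|\le Ch .
\]
Let $\mathcal C_D=\{0<t<D\}$. The infimum of $E(\cdot\,;\mathcal C_D)$ with these boundary values is $\Psi^h_D/h$. For bounded $t$, the differential of the coordinate map is within $O(h)$ of a rotation, and its second derivatives are $O(h)$.

\begin{proof}[Proof of Proposition \ref{prop:layer}]
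The affine competitor gives $\mu\le CLD$. By restriction, $\mu$ is superadditive in $L$ and nondecreasing in $D$. Hence $\mu/L\to\psi_D$ boundedly as $L\to\infty$. Moreover $\mu$ is continuous in $x'$, by hypothesis ii), because the boundary values can be adjusted by adding a small affine map. In the substrate case this map has zero third component, as do the similar corrections below.

Fix $L$, and cut $\mathcal C_D$ into $\lfloor P/L\rfloor$ boxes $\{s_j<s<s_j+L\}$ and a remainder. Let $x_j'\in\partial\Omega$ correspond to $s_j$. On the $j$-th box, $v_0$ differs from the datum in \eqref{cell} at $x_j'$ by a map with gradient $O(h)$. Subtracting this map and changing coordinates turns competitors on the box into competitors for $\mu(x_j';L,D)$, and conversely. By ii), an energy $e$ changes by at most $C_{L,D}h(1+e)$. Summing over $j$ gives
\begin{equation}\label{lowerlayer}
\liminf_{h\to0}\Psi_D^h\ge\int_{\partial\Omega}\frac{\mu(x';L,D)}{L}\,d\mathcal H^1 .
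\end{equation}

For the opposite inequality let $L\ge16D^2$, and take a competitor $v$ for \eqref{cell} with energy at most $\mu+1$. Among the first $\lfloor\sqrt L\rfloor$ intervals of length $D$ in $s$, one carries energy at most $CD\sqrt L$. Across it we interpolate linearly between $v$ and $sa+x_3b$, and to its left we use the affine map. We do the same at the right end. By Poincar\'e's inequality in $t$, the energy increases by at most $CD^2\sqrt L$. After transfer to the boxes, these maps equal $v_0$ on the lateral sides, so they fit together. We use $v_0$ on the remainder. Thus
\[
\limsup_{h\to0}\Psi_D^h\le\Psi_D+CD^2L^{-1/2}.
\]
Let $L\to\infty$ here and in \eqref{lowerlayer}.
\end{proof}

\subsection{Lower bound}

Every admissible $u^h$ satisfies $h^{-1}\mathcal E^h(u^h)\ge\Psi^h_D$. Proposition \ref{prop:layer} gives $\liminf h^{-1}\mathcal E^h(u^h)\ge\Psi_D$, and $\Psi_D\uparrow\Psi$ by monotone convergence. This completes the proof of Theorem \ref{thm:lower}.

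\section{Proof of Theorem 3}

The proof has three ingredients. The first is the rounding of a straight fold (Lemma \ref{lem:hinge}), which lets us join two sheets of low energy that meet along a line (Lemma \ref{lem:glue}). The second, Proposition \ref{prop:fold}, turns a strictly short map into a deformation of low energy. It rests on Lemmas \ref{lem:local}--\ref{lem:origami}, and it measures the short map by the curvature of its graph in an indefinite metric. The third produces a short map for which this curvature is controlled. Lemma \ref{lem:shrink} contracts the edge of the boundary layer, and Lemma \ref{lem:flow} extends the contracted curve. Until the end of Proposition \ref{prop:fold}, the constants $c$ and $C$ are universal.

\subsection{Rounding a fold}

\begin{lemma}\label{lem:hinge}
Let $A^\pm(s,t,x_3)$ be rigid motions that agree on the axis $\{t=0,\ x_3=\frac12\}$, and let $\sigma\ge1$. There is a Lipschitz map $H$ on $\R^2\times(0,1)$ such that $H=A^\pm$ for $\pm t\ge\sigma$ and $\dist(\nabla H,SO(3))\le C/\sigma$. In particular $|H-A^\pm|\le C\sigma$ for $|t|\le\sigma$.
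\end{lemma}

\begin{proof}
After a rigid motion of the target, $A^\pm$ keeps $s$ and rotates $(t,x_3-\frac12)$ by the angle $\pm\phi$, where $|\phi|\le\pi/2$. On $[0,1]$ let $\vartheta_0(t)=\phi t$. Let $\vartheta_1$ be piecewise affine with values $0,2\phi,2\phi,\phi$ at $0,\frac14,\frac34,1$. Then
\[
\int_0^1(1-\cos\vartheta_0)\le1-\cos\phi\le\tfrac12(1-\cos2\phi)\le\int_0^1(1-\cos\vartheta_1).
\]
So some convex combination $\vartheta$ of $\vartheta_0$ and $\vartheta_1$ has $\int_0^1\cos\vartheta=\cos\phi$. Extend it to an odd function equal to $\phi$ on $[1,\infty)$. Let $k$ be the plane curve with $k'=(\cos\vartheta,\sin\vartheta)$ and $k(1)=(\cos\phi,\sin\phi)$. Then $k(t)=t(\cos\phi,\pm\sin\phi)$ for $\pm t\ge1$. We take
\[
H=\big(s,\ \sigma k(t/\sigma)+(x_3-\tfrac12)k'(t/\sigma)^\perp\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:glue}
Let $M\ge2$ and $P\ge M^3$, and let $S$ be the flat strip $\R/P\mathbf Z\times(-M,M)$. Suppose that $u^\pm\in W^{1,2}(S\times(0,1),\R^3)$ satisfy
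\[
E_0(u^+;S)+E_0(u^-;S)+\int_0^P|\bar u^+-\bar u^-|^2(s,0)\,ds\le\epsilon P .
\]
Then there is a map $u$, equal to $u^\pm$ at $t=\pm M$, with $E_0(u;S)\le(C/M+C_M\epsilon)P$. At each point, $u$ is within $CM$ of a convex combination of $u^+$ and $u^-$.
\end{lemma}

\begin{proof}
Cut $S$ into rectangles of length between $M^3$ and $2M^3$. Fix one, and let $\epsilon_j$ be its contribution to the left side of the hypothesis. By \eqref{rigidity} there are rigid motions with $\|u^\pm-A^\pm\|^2_{W^{1,2}}\le C_M\epsilon_j$ over the rectangle. By the trace theorem, the affine map $A^+-A^-$ is bounded by $C_M\sqrt{\epsilon_j}$ on the axis of the rectangle. We may therefore change $A^+$, keeping the estimate, so that $A^+=A^-$ on the axis.

Let $H$ be given by Lemma \ref{lem:hinge} with $\sigma=M$. Let $\zeta=(t+M)/(2M)$. Let $\chi(s)=\min(1,d(s)/M)$, where $d$ is the distance to the ends of the rectangle. Define
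\[
u=\zeta(u^+-A^+)+(1-\zeta)(u^--A^-)+\big[\chi H+(1-\chi)(\zeta A^++(1-\zeta)A^-)\big].
\]
This differs from $\zeta u^++(1-\zeta)u^-$ by at most $CM$, and agrees with it on the boundary of the rectangle. So the pieces fit together. The bracket has bounded gradient, and it equals $H$ outside a set of area $4M^2$. Hence the rectangle has energy at most $CM^2+C_M\epsilon_j$. There are at most $P/M^3$ rectangles.
\end{proof}

\subsection{Folding a strictly short map}

On $V=\R^2\times\R^3$ consider the quadratic form
\[
q(\xi,\eta)=|\eta|^2-|\xi|^2,
\]
with bilinear form $\langle\cdot,\cdot\rangle$. A linear map $\R^2\to\R^3$ is an isometry if and only if its graph is \emph{null}, that is, $q$ vanishes on it. It has norm less than $1$ if and only if $q$ is negative definite on its graph. The isometries of $q$ act transitively on these negative planes, and this is the source of our uniform constants. Graphs of origami maps are viewed in the same way, for a different purpose, in \cite{CLR}.

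A negative plane $N$ defines a Euclidean norm by $\|w\|_N^2=q(w)-2q(\pi_Nw)$, where $\pi_N$ is the $q$-orthogonal projection onto $N$. We have $|\langle w,w'\rangle|\le\|w\|_N\|w'\|_N$.

In this subsection $y:\R^2\to\R^3$ is smooth and $\sup|\nabla y|<1$. Let $X(p)=(p,y(p))$. Let $N_p$ be the tangent plane of the surface $X(\R^2)$ at $X(p)$, and write $\|\cdot\|_p$ for its norm. The form $-q$ induces the complete metric
\[
G=\Id-\nabla y^T\nabla y .
\]
We write $d_G$ and $B_G$ for its distance and its balls, and $J=(\det G)^{-1/2}$. The second fundamental form $\II(\zeta,\zeta)$ is the component of $(0,\partial_\zeta^2y)$ in $N_p^\perp$, where $q$ is positive definite. Explicitly,
\begin{equation}\label{II}
q(\II(\zeta,\zeta))=|\partial_\zeta^2y|^2+k\cdot G^{-1}k,\qquad k=\nabla y^T\partial_\zeta^2y .
\end{equation}
Let $|\II|^2$ be the maximum of \eqref{II} over $G$-unit vectors $\zeta$. A \emph{scale function} for $y$ is a bounded function $m>0$ such that
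\begin{equation}
m\text{ is $1$-Lipschitz for }d_G\qquad\text{and}\qquad|\II|\le1/m .
\end{equation}
\emph{Adapted coordinates} at $p$ are given by an affine isometry of $q$ that sends $X(p)$ to $0$ and $N_p$ to $\R^2\times\{0\}$. In them $\|\cdot\|_p$ is the Euclidean norm. We write $\mathbf e$ for the vector $(0,e_3)$ of the original coordinates.

\begin{lemma}\label{lem:local}
Let $m$ be a scale function for $y$, and fix $p$.
\begin{itemize}
\item[a)] In adapted coordinates, the surface is the graph of a map $f:\R^2\to\R^3$ with $|\nabla f|<1$. For $|\zeta|\le m(p)/2$ we have $|\nabla^2f(\zeta)|\le C/m(p)$ and $|f(\zeta)|\le|\zeta|^2/m(p)$. For $p'\in B_G(p,cm(p))$, the quantities $\|\cdot\|_{p'}$, $J(p')$ and $m(p')$ are comparable to their values at $p$.
\item[b)] If $\|(\xi,\eta)-X(p)\|_p\le\epsilon m(p)$ with $\epsilon<\frac18$, then $d_G(\xi,p)\le4\epsilon m(p)$ and $|\eta-y(\xi)|\le5\epsilon m(p)$.
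\item[c)] Suppose a triangle in a null plane has diameter $d$ and angles at least $\alpha$ in the norm $\|\cdot\|_p$. Then its image under $(\xi,\eta)\mapsto\xi$ has diameter at most $4J(p)d$ and angles at least $c\alpha/J(p)$.
\item[d)] If $y_3\ge0$ on $\R^2$ and $\|\mathbf e\|_p\ge2$, then $y_3(p)\ge\|\mathbf e\|_p\,m(p)/16$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $m_0=m(p)$. Let $\tanh\beta_1$ and $\tanh\beta_2$ be the singular values of $\nabla y(p)$. Put $C_i=\cosh\beta_i$ and $S_i=\sinh\beta_i$, so that $J(p)=C_1C_2$. In suitable orthonormal bases of $\R^2$ and $\R^3$, the passage from adapted to original coordinates is, up to a translation, the product of the two maps
\begin{equation}\label{boost}
(\xi_i,\eta_i)\mapsto(C_i\xi_i+S_i\eta_i,\ S_i\xi_i+C_i\eta_i),\qquad i=1,2 .
\end{equation}

a) The projection of the surface onto $N_p$ does not decrease lengths, and $G$ is complete. So it is a covering map, hence a diffeomorphism, and the surface is a graph with $|\nabla f|<1$. The point over $\zeta$ has $G$-distance at most $|\zeta|$ from $p$. Thus $m\ge m_0/2$ there if $|\zeta|\le m_0/2$. Formula \eqref{II}, applied to $f$, then bounds the second derivative of $f$ in any unit direction by $2/m_0$. Since $f(0)=0$ and $\nabla f(0)=0$, the bounds on $f$ follow.

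In particular $|\nabla f|\le\frac12$ on a disc of radius $cm_0$, which gives the comparability of the norms. On that disc the area element of $G$ is comparable to $d\zeta$. By \eqref{boost}, the map from $\zeta$ to the original base point has Jacobian $J(p)\det\big(\Id+\mathrm{diag}(\tanh\beta_i)\nabla(f_1,f_2)\big)$. This is comparable to $J(p)$, and so $J$ is as well.

b) By a), $|\zeta|-|f(\zeta)|\ge\min(|\zeta|/2,m_0/4)$ for all $\zeta$. Let $(\zeta_0,f_0)$ and $(\zeta,f(\zeta))$ be the adapted coordinates of $(\xi,\eta)$ and $X(\xi)$. Evaluating $q$ on their difference gives
\[
0\le|\eta-y(\xi)|^2=|f_0-f(\zeta)|^2-|\zeta_0-\zeta|^2 .
\]
Hence $|\zeta|-|f(\zeta)|\le2\epsilon m_0<m_0/4$, so $|\zeta|\le4\epsilon m_0$. Both claims follow.

c) A null plane is the graph of a linear isometry. On it the Euclidean norm is $\sqrt2|\xi|$, and $\eta_1=k\cdot\xi$ for some $|k|\le1$. The map \eqref{boost} with $i=1$ changes $\xi$ by the matrix
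\[
\begin{pmatrix}C_1+S_1k_1&S_1k_2\\0&1\end{pmatrix}.
\]
Its determinant is $C_1+S_1k_1\in(0,2C_1)$. The sum of the squares of its entries is at most $2C_1(C_1+S_1k_1)$. So its norm and the ratio of its singular values are both at most $2C_1$. The image plane is again null, and we repeat the argument with $i=2$. For the product both quantities are at most $4J(p)$.

d) Let $(k,k')$ be the adapted coordinates of the vector $\mathbf e$. Then $|k'|^2=1+|k|^2$. Since $\|\mathbf e\|_p\ge2$, we get $|k|\ge1$, $|k'|\le\sqrt2|k|$ and $\|\mathbf e\|_p\le2|k|$. Over $\zeta=m_0k/(4|k|)$ the value of $y_3$ is
\[
y_3(p)-k\cdot\zeta+k'\cdot f(\zeta)\le y_3(p)-|k|m_0/8 ,
\]
and this value is nonnegative.
\end{proof}

Next we need a graded mesh. We use a variant of the quadtree meshes of \cite{BEG}.

\begin{lemma}\label{lem:mesh}
Let $\varrho>0$ be a $1$-Lipschitz function on $\R^2$. There is a locally finite triangulation of $\R^2$ with the following properties.
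\begin{itemize}
\item[a)] A triangle containing $x$ has diameter between $c\varrho(x)$ and $\varrho(x)$.
\item[b)] Up to translations and dilations, the pairs of triangles that share an edge belong to a universal finite list.
\item[c)] The two angles opposite to any edge add up to less than $\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a linear map $B$, close to the identity, that maps neither $(e_1,e_2)$ nor $(e_1+e_2,e_1-e_2)$ to an orthogonal pair. Let $\varrho'=\frac1{10}\varrho\circ B$. Tile the plane by the maximal dyadic squares $Q$ whose side is at most $\min_Q\varrho'$. By maximality the side exceeds $\varrho'(x)/3$ for all $x\in Q$. So the sides of touching squares differ at most by a factor $2$.

Join the centre of each square to its corners, and to those midpoints of its sides that are corners of other squares. This is a triangulation by right isosceles triangles. The angles opposite to an edge add up to at most $3\pi/4$, unless the edge is the hypotenuse of both its triangles. In that case the two triangles form a square, with sides parallel to the axes or to the diagonals. These exceptional squares do not overlap.

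Now apply $B$. Each exceptional square becomes a parallelogram that is not a rectangle, and we divide it along its shorter diagonal. Then c) holds for that diagonal. It holds for the other edges because $B$ is close to the identity.
\end{proof}

\begin{lemma}\label{lem:origami}
Let $m$ be a scale function for $y$. There are a locally finite triangulation of $\R^2$ and a continuous map $z:\R^2\to\R^3$, affine and isometric on each face, such that $|z-y|\le m$. If $y_3\ge0$, then $z_3\ge cm$. To each face $F$ we can assign a point $p_F$ and a set $S_F$ such that, with $m_F=m(p_F)$ and $J_F=J(p_F)$:
\begin{itemize}
\item[a)] $F\cup S_F\subset B_G(p_F,m_F/100)$;
\item[b)] $F$ has diameter at most $CJ_Fm_F$ and angles at least $c/J_F$;
\item[c)] the sets $S_F$ are disjoint, and $S_F$ has area at least $cJ_Fm_F^2$;
\item[d)] faces that share an edge have comparable values of $m_F$ and of $J_F$.
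\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: isothermal coordinates.} The metric $G$ is smooth and uniformly equivalent to the Euclidean one. By the measurable Riemann mapping theorem \cite{AIM}, there are smooth global coordinates $x\in\R^2$ in which $G=\lambda^2|dx|^2$. We regard $X$, $y$ and $m$ as functions of $x$, and we put $r=m/\lambda$. We claim that
\begin{equation}\label{iso}
|\nabla\log\lambda|\le C/r,\qquad|\nabla r|\le C,\qquad\|\nabla^2X(x)\|_x\le C\lambda/r .
\end{equation}
Fix a point, and rescale so that $m=1$ there. In the chart $\zeta$ of Lemma \ref{lem:local}, $G$ is uniformly elliptic and Lipschitz on a disc of universal radius, with universal constants. By the Korn--Lichtenstein theorem, a smaller such disc has isothermal coordinates that are bi-Lipschitz with a universal constant. The transition from these to $x$ is conformal and injective. Koebe's distortion and one-quarter theorems therefore show that $\log\lambda$ has oscillation at most $C$ on the $x$-disc of radius $cr$ about our point. By the Gauss equation the curvature of $G$ is at most $C/m^2$ in modulus, so $|\Delta\log\lambda|\le C/r^2$ on that disc.

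The interior gradient estimate gives the first bound in \eqref{iso}. The second follows because $|\nabla m|\le\lambda$. For the third, the tangential part of $\nabla^2X$ is given by the Christoffel symbols, and its normal part is $\II$.

\emph{Step 2: a normal field and a lift.} There is a locally Lipschitz field $n(x)\in N_x^\perp$ with
\begin{equation}\label{normal}
q(n)=1,\qquad\|\nabla n(x)\|_x\le C/r .
\end{equation}
To build it, apply Lemma \ref{lem:mesh} with $\varrho$ a small universal multiple of $r$. Over each triangle, the Gram--Schmidt process gives an orthonormal frame of the normal bundle with derivatives at most $C/r$. Choose $n$ arbitrarily at the vertices, and join these values along the edges with speed at most $C/r$. On the boundary of a triangle, $n$ is then a loop of bounded length in the sphere $S^2$. Such a loop misses a cap of universal radius. By stereographic projection it extends to the triangle with Lipschitz constant $C/r$.

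Let $\delta>0$ be a small universal constant. If $y_3\ge0$ everywhere, put
\[
X'=X+\sqrt\delta\,(m/10-y_3)_+\,\mathbf e ,
\]
and otherwise put $X'=X$. In the first case Lemma \ref{lem:local} d) gives $\|\mathbf e\|_x<2$ wherever $y_3<m/8$. So $(m/10-y_3)_+$ is $3$-Lipschitz for $d_G$, and
\begin{equation}\label{lift}
\|X'(x)-X(x)\|_x\le\sqrt\delta\,m,\qquad\langle X'(x),\mathbf e\rangle\ge\sqrt\delta\,\|\mathbf e\|_x\,m/20 .
\end{equation}

\emph{Step 3: a flat model.} Let $\mathcal T$ be the triangulation of the $x$-plane given by Lemma \ref{lem:mesh} for $\varrho=\delta r$. Let $o_\Delta$ and $R_\Delta$ be the circumcentre and circumradius of $\Delta\in\mathcal T$. By property c), $\mathcal T$ is a Delaunay triangulation, and adjacent triangles have distinct circumcentres. So the Voronoi cell of a vertex $A$ is the convex polygon whose vertices are the $o_\Delta$ with $A\in\Delta$.

Let $e=AB$ be the common edge of $\Delta$ and $\Delta'$. Let $2\alpha\in(0,\pi)$ be the angle of the triangle $(A,o_\Delta,o_{\Delta'})$ at $A$, and let $o_e$ be the point where its bisector meets $[o_\Delta,o_{\Delta'}]$. By symmetry, $B$ gives the same angle and the same point. The triangles $(A,o_\Delta,o_e)$, with $A\in e\subset\Delta$, subdivide the Voronoi cells. They form a triangulation $\mathcal T'$ with finitely many shapes.

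Fix a unit vector $n_0\in\R^3$, and for each edge any unit vector $n_e\perp n_0$. Lift the vertices of $\mathcal T'$ to $V$ by
\begin{equation}\label{model}
\hat A=(A,0),\qquad\hat o_\Delta=(o_\Delta,R_\Delta n_0),\qquad
\hat o_e=\big(o_e,\ |o_e-A|(\cos\alpha\,n_0+\sin\alpha\,n_e)\big).
\end{equation}
This is the familiar origami fold of a kite along its angle bisectors. By the law of cosines, every edge of $\mathcal T'$ lifts to a null segment. We need two nondegeneracy properties.
\begin{itemize}
\item The three vectors from $\hat o_\Delta$ to the lifted vertices of $\Delta$ are linearly independent, since $R_\Delta>0$.
\item The four vectors from $\hat o_e$ to $\hat A,\hat B,\hat o_\Delta,\hat o_{\Delta'}$ are linearly independent. Indeed, these four points lie in $\R^2\times\R n_0$, and $\hat o_e$ does not. Modulo the line $\hat A\hat B$, the last two have the form $(d,\sqrt{d^2+|e|^2/4})$ with different values of $d$. These vectors are not proportional, so the four points are not coplanar.
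\end{itemize}

\emph{Step 4: perturbation.} Given $x_0$, choose adapted coordinates in which $\nabla X(x_0)=\lambda(x_0)(\Id,0)$ and $n(x_0)=(0,n_0)$. Move the origins to $x_0$ and $X'(x_0)$. Divide lengths by $\delta r(x_0)$ in the plane and by $\delta m(x_0)$ in $V$. We call this the blow-up at $x_0$. On any ball of universally bounded radius, the triangles of $\mathcal T$ now have size comparable to $1$, and Steps 1 and 2 give
\begin{equation}\label{blowup}
X'(x)=(x,0)+O(\sqrt\delta),\qquad\nabla X=(\Id,0)+O(\delta),\qquad n=(0,n_0)+O(\delta).
\end{equation}

We define a map $\tilde X$ on the vertices of $\mathcal T'$. At the vertices of $\mathcal T$ let $\tilde X=X'$. For a triangle $\Delta$, work in the blow-up at $o_\Delta$, and consider the three equations $q(w-\tilde X(A))=0$, where $A$ runs over the vertices of $\Delta$. In the model \eqref{model} their differential in $w$ is onto, by the first nondegeneracy property. So the implicit function theorem gives a solution $w=\tilde X(o_\Delta)$ within $O(\sqrt\delta)$ of $\hat o_\Delta$. The constant is universal by Lemma \ref{lem:mesh} b). In unscaled terms, $\tilde X(o_\Delta)$ is within $C\delta^{3/2}m$ of $(X'+\lambda R_\Delta n)(o_\Delta)$. By \eqref{blowup}, it is therefore within $O(\sqrt\delta)$ of its model position in every nearby blow-up as well.

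For an edge $e$, work in the blow-up at $o_e$. By the second nondegeneracy property, there is a point $\tilde X(o_e)$ within $O(\sqrt\delta)$ of $\hat o_e$ that is joined by null segments to $\tilde X(A)$, $\tilde X(B)$, $\tilde X(o_\Delta)$ and $\tilde X(o_{\Delta'})$.

Extend $\tilde X$ affinely to the triangles of $\mathcal T'$. In any blow-up, \eqref{blowup} shows that the $\R^2$-component of $\tilde X$ is within $O(\sqrt\delta)$ of the identity at the nearby vertices. So its gradient is $\Id+O(\sqrt\delta)$ on the unit ball. Each image triangle has three null sides, and hence lies in a null plane. In the norm $\|\cdot\|_x$ of any of its parameter points $x$, it has angles at least $c$ and lies within $C\delta m(x)$ of $X'(x)$.

\emph{Step 5: projection.} Write $\tilde X=(\tilde\xi,\tilde\eta)$ in the original coordinates of $V$. By Step 4, near any point $\tilde X$ parametrizes injectively the graph, in adapted coordinates, of a piecewise affine isometry of a small disc. Such a map is $1$-Lipschitz. So for distinct $x,x'$ near this point, the vector $\tilde X(x)-\tilde X(x')$ is nonzero and has $q\le0$. This forces $\tilde\xi(x)\ne\tilde\xi(x')$. By invariance of domain, $\tilde\xi$ is a local homeomorphism.

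Lemma \ref{lem:local} b) applies with $\epsilon=C\sqrt\delta$. Since $m$ is bounded, it shows that $\tilde\xi$ stays at bounded distance from the coordinate change $x\mapsto p$. Hence $\tilde\xi$ is proper, so it is a covering map and thus a homeomorphism of the plane.

Let $z=\tilde\eta\circ\tilde\xi^{-1}$. The faces are the images under $\tilde\xi$ of the triangles of $\mathcal T'$. For a face $F$, let $S_F$ be the interior of the corresponding triangle of $\mathcal T'$, regarded as a set of points $p$, and choose $p_F\in S_F$. For small $\delta$, Lemma \ref{lem:local} b) gives a) and $|z-y|\le m$. Lemma \ref{lem:local} c) gives b). The $G$-area of $S_F$ is comparable to $\delta^2m_F^2$, so Lemma \ref{lem:local} a) gives c) and d). Finally, if $y_3\ge0$, then \eqref{lift} gives
\[
z_3\ge(\sqrt\delta/20-C\delta)\,\|\mathbf e\|_{p_F}\,m_F\ge cm\qquad\text{on }F.\qedhere
\]
\end{proof}

We now round the folds. For $U\subset\R^2$ let $U^+=\{p:d_G(p,U)\le m(p)/2\}$.

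\begin{proposition}\label{prop:fold}
There is a universal $m_*$ with the following property. Let $m\ge m_*$ be a scale function for $y$, and let $z$ be the $1$-Lipschitz map of Lemma \ref{lem:origami}. Then there is $u:\R^2\times(0,1)\to\R^3$ with $|\nabla u|\le C$ and $|u-y|\le Cm$, such that for every Borel set $U$
\begin{equation}\label{foldenergy}
E_0(u;U)\le C\int_{U^+}m^{-5/4}\,dp,\qquad\int_U|\bar u-z|^2\,dp\le C\int_{U^+}m^{-1/4}\,dp .
\end{equation}
If $y_3\ge0$, then $u_3\ge0$.
\end{proposition}

The ridges of \cite{CM} have a better exponent than $5/4$. For us it matters only that the exponent exceeds $1$ and that $C$ does not depend on $1-\sup|\nabla y|$.

\begin{proof}
Let $n^\sharp$ be a mollification of $\partial_1z\times\partial_2z$ with radius $1$, and let $u^\sharp=z+(x_3-\frac12)n^\sharp$. This map has bounded gradient and $\bar u^\sharp=z$. At distance at least $1$ from the edges, it is a rigid motion over each face.

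For each edge $e$ choose an adjacent face $F$, and let $\sigma=m_F^{1/4}$. Let $Q_e$ be the rectangle of points within $\sigma$ of $e$ whose projection on $e$ is at least $C_1J_F\sigma$ away from both endpoints. It may be empty. If $C_1$ is large, Lemma \ref{lem:origami} b), d) shows that the $2$-neighbourhood of $Q_e$ lies in the quadrilateral formed by the endpoints of $e$ and the incentres of the two adjacent faces. So the rectangles are disjoint.

The rigid motions of the two faces agree on $e\times\{\frac12\}$. Let $H_e$ be the map of Lemma \ref{lem:hinge}. Let $\chi_e=\min(1,d/\sigma)$, where $d$ is the distance to the two sides of $Q_e$ that cross $e$. Define
\[
u=u^\sharp+\chi_e(H_e-u^\sharp)\quad\text{over }Q_e,\qquad u=u^\sharp\quad\text{elsewhere}.
\]
On the sides of $Q_e$ parallel to $e$ we have $H_e=u^\sharp$, and inside we have $|H_e-u^\sharp|\le C\sigma$. So $u$ is continuous, $|\nabla u|\le C$, and $|u-z|\le Cm^{1/4}$. For large $m_*$, the inequality $z_3\ge cm$ implies $u_3\ge0$.

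Let $Q_e'$ be the union of $Q_e$ and the $1$-neighbourhood of $e$. Both integrands on the left of \eqref{foldenergy} vanish outside these sets. Where $\chi_e=1$ the energy density is at most $C/\sigma^2$. The rest of $Q_e'$ has area at most $C(J_F\sigma+\sigma^2)$. Since $|e|\le CJ_Fm_F$,
\begin{align*}
E_0(u;Q_e')&\le C\Big(\frac{J_Fm_F}{\sigma}+J_F\sigma+\sigma^2\Big)\le CJ_Fm_F^{3/4}\le C\int_{S_F}m^{-5/4},\\
\int_{Q_e}|\bar u-z|^2&\le CJ_Fm_F\sigma^3\le C\int_{S_F}m^{-1/4}.
\end{align*}
If $Q_e'$ meets $U$, then $S_F\subset U^+$, by Lemma \ref{lem:origami} a) and $G\le\Id$. The sets $S_F$ are disjoint and each is used at most three times. Summing over $e$ gives \eqref{foldenergy}.
\end{proof}

A first application is the opening claim of Theorem \ref{thm:upper}.

\begin{lemma}\label{lem:finite}
We have $0<\psi\le C$ on $\partial\Omega$, with $C$ depending only on $W$ and $b$.
\end{lemma}

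\begin{proof}
If $\mu(x';1,1)=0$, then by \eqref{rigidity} a minimizing sequence subconverges to a rigid motion with trace $sa+x_3b$. This contradicts $|a|<1$.

For the upper bound, apply Proposition \ref{prop:fold} to $y(s,t)=sa$, with $m=m_*+\min(|t|,D)$ and $U=(0,L)\times(0,D)$. Here $G=(1-|a|^2)ds^2+dt^2$ and $\II=0$. On $U^+$ we have $|t|\le2(D+m_*)$ and $-C'\le s\le L+C'$, with $C'$ independent of $L$. So $E_0(u;U)\le C(L+2C')$. Interpolating between $u$ and $sa+x_3b$ on $0<t<1$ costs at most $CL$. Dividing by $L$ and letting $L\to\infty$ gives $\psi_D\le C$ for all $D\ge1$.
\end{proof}

\subsection{Contracting and extending a curve}

We write $\av$ for the mean in $s$ over one period. The next lemma plays the role of the factor $1-Ch$ in the ansatz of \cite{PG}. Our curve is almost short only on average, so the amount of contraction must vary along it.

\begin{lemma}\label{lem:shrink}
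Let $\Lambda<1$, $C_0\ge1$, $0<\epsilon\le1$ and $D>0$. Let $g,\gamma_0\in W^{1,2}(\R/P\mathbf Z,\R^3)$ satisfy
\[
|g'|\le\Lambda,\qquad\av(|\gamma_0'|-1)_+^2\le C_0\epsilon .
\]
Suppose that every interval of length $D$ contains a point where $|\gamma_0-g|\le C_0D$. If $P/D$ is large enough, there is a smooth $P$-periodic curve $\gamma$ with
\begin{equation}\label{shrink}
|\gamma'|\le1-c\sqrt\epsilon,\qquad|\gamma-g|\le CD,\qquad
\av\big(|\gamma'-\gamma_0'|^2+D^{-2}|\gamma-\gamma_0|^2\big)\le C\epsilon .
\end{equation}
If $\gamma_0\cdot e_3\ge0$, then $\gamma\cdot e_3\ge0$. All constants depend only on $\Lambda$ and $C_0$.
\end{lemma}

\begin{proof}
Let $K=(4C_0+4)/(1-\Lambda)$. Divide the circle into intervals $I_j=[s_j,s_{j+1}]$ of length between $KD$ and $3KD$, with $|\gamma_0-g|\le C_0D$ at the endpoints. The mean $a_j$ of $\gamma_0'$ over $I_j$ satisfies $|a_j|\le\Lambda+2C_0/K$. Write $\gamma_0'=p+d$, where $|p|\le1$ and $|d|=(|\gamma_0'|-1)_+$. Let $d_j$ be the mean of $d$ over $I_j$, and set
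\[
F_j=\int_{I_{j-1}\cup I_j\cup I_{j+1}}|d|,\qquad\alpha_j=\min\{1,\ \sqrt\epsilon+2F_j/D\}.
\]
Define $\gamma_1$ by $\gamma_1(s_j)=\gamma_0(s_j)$ and
\[
\gamma_1'=(1-\alpha_j)(p+d_j)+\alpha_ja_j\qquad\text{on }I_j .
\]
This is consistent, because the right side has mean $a_j$. Let $k$ be the piecewise affine function with $k(s_j)=\min\{D,\,2\int_{I_{j-1}\cup I_j}|d|\}$, and let $\gamma=\gamma_1+ke_3$.

On $I_j$ we have $0\le k\le\alpha_jD$, $|k'|\le\alpha_j/K$ and $(1-\alpha_j)|d_j|\le\alpha_j/K$. Hence
\[
|\gamma'|\le1-\alpha_j+\alpha_j\Big(\Lambda+\frac{2C_0+2}K\Big)=1-\frac{1-\Lambda}2\,\alpha_j,\qquad|\gamma'-\gamma_0'|\le|d|+C\alpha_j .
\]
By the Cauchy--Schwarz inequality, $\sum\alpha_j^2|I_j|\le C\epsilon P$. Together with Poincar\'e's inequality for $\gamma_1-\gamma_0$ on each $I_j$, this gives \eqref{shrink}.

On $I_j$, the curve $\gamma_1$ is a convex combination of $\gamma_0$ and its chord, minus $(1-\alpha_j)\int_{s_j}^s(d-d_j)$. If $\alpha_j=1$ the last term vanishes. Otherwise its length is at most $2\int_{I_j}|d|\le k$. So the sign condition is preserved. Finally, a mollification on a very small scale makes $\gamma$ smooth and keeps all these properties.
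\end{proof}

The graph of the contracted curve is a timelike curve in Minkowski space. We extend it by moving this graph with its curvature vector. Estimates of the kind used below are standard for mean curvature flow in indefinite signature; see \cite{Eck,LL}. For curves the proof is short, so we include it.

\begin{lemma}\label{lem:flow}
Let $\ell,\rho>0$, and let $\gamma$ be a smooth $P$-periodic curve with $|\gamma'|^2\le1-\rho$. There is a smooth map $y^0:\R^2\to\R^3$, $P$-periodic in $s$, with the following properties.
\begin{itemize}
\item[a)] $G\ge\frac34dt^2$ and $|\II|\le C/(\ell+|t|)$, with $C$ universal.
\item[b)] $G\ge c(\rho)\,\Id$, with $c(\rho)>0$.
\item[c)] $|y^0(s,t)-\gamma(s)|\le\ell+|t|$.
\item[d)] $|y^0(s,t)-g(s)|\le\max|\gamma-g|+\rho^{-1}(\ell^2+t^2)\max|g''|$ for every smooth $P$-periodic $g$. If $\gamma\cdot e_3\ge0$, then $y^0_3\ge0$.
\end{itemize}
\end{lemma}

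\begin{proof}
Let $Z(s,\theta)$ be the maximal smooth periodic solution of the parabolic system
\begin{equation}\label{flow}
\partial_\theta Z=\frac{\partial_s^2Z}{1-|\partial_sZ|^2},\qquad Z(\cdot,0)=\gamma .
\end{equation}
Put $\omega=|\partial_sZ|^2$ and $A=(1-\omega)^{-1}$. Then $\partial_\theta\omega\le\partial_s(A\,\partial_s\omega)$. By the maximum principle $\omega\le1-\rho$, so $1\le A\le1/\rho$.

Consider the curves $\Gamma=(s,Z)$ in $\R\times\R^3$, with the form $q=|Z|^2-s^2$. Let $\tau$ be arclength for $-q$, and let $T=\partial_\tau\Gamma$ and $\kappa=\partial_\tau T$. The normal part of $(0,\partial_\theta Z)$ is $\kappa$. So after a reparametrization $\partial_\theta\Gamma=\kappa$. The form $q$ is positive on the normal bundle. Let $\nabla$ and $\nabla_\theta$ be the normal parts of $\partial_\tau$ and $\partial_\theta$, and let $k_j=q(\nabla^j\kappa)$. We compute
\[
\partial_\theta\partial_\tau=\partial_\tau\partial_\theta-k_0\partial_\tau,\qquad\partial_\theta T=\nabla\kappa,
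\]
\begin{equation}\label{kappa}
\partial_\tau\kappa=\nabla\kappa+k_0T,\qquad\partial_\theta\kappa=\nabla^2\kappa-k_0\kappa+\langle\kappa,\nabla\kappa\rangle T ,
\end{equation}
and, for any normal field $\varphi$,
\[
\nabla_\theta\nabla\varphi=\nabla\nabla_\theta\varphi-k_0\nabla\varphi+\langle\varphi,\nabla\kappa\rangle\kappa-\langle\varphi,\kappa\rangle\nabla\kappa .
\]
With $\Box=\partial_\theta-\partial_\tau^2$, these identities give
\[
\Box k_0=-2k_1-2k_0^2,\qquad\Box k_1\le-2k_2+Ck_0k_1,\qquad\Box k_2\le Ck_0k_2+Ck_1^2 .
\]
By the first equation $\max k_0$ does not increase. So $\partial_s^2Z$ and $\partial_\theta Z$ stay bounded. Then $A$ is uniformly H\"older continuous, and Schauder estimates for the components of \eqref{flow} show that $Z$ exists for all $\theta\ge0$.

The first equation also gives $k_0\le1/(2\theta)$. For a large universal $C'$, the function $(\theta-1)k_1+C'k_0$ is then a subsolution on $1\le\theta\le3$. So $k_1\le C$ on $2\le\theta\le3$. On that interval $\Box((\theta-2)k_2+C'k_1)\le C$, so $k_2\le C$ at $\theta=3$. By parabolic scaling,
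\begin{equation}\label{smoothing}
k_0\le\frac1{2\theta},\qquad k_1\le\frac C{\theta^2},\qquad k_2\le\frac C{\theta^3}\qquad\text{for all }\theta>0 .
\end{equation}

Define
\[
y^0(s,t)=Z(s,\theta(t)),\qquad\theta(t)=(\ell^2+t^2)/8 .
\]
Let $e_t\in V$ be the unit vector of the $t$-axis, so that $q(e_t)=-1$. The graph of $y^0$ is parametrized by $\Gamma(\cdot,\theta(t))+te_t$. Its tangent plane is spanned by the orthogonal vectors $T$ and $e_t+\theta'\kappa$, and $\theta'^2k_0\le\frac14$. Hence $G\ge\frac34dt^2$. Moreover, the norm of the tangent plane is universally equivalent to $\|\cdot\|_N$, where $N$ is spanned by $T$ and $e_t$. In the above basis, $\II$ consists of the normal parts of
\[
\kappa,\qquad\theta'\partial_\tau\kappa,\qquad\theta''\kappa+\theta'^2\partial_\theta\kappa .
\]
By \eqref{kappa} and \eqref{smoothing}, each of these has $N$-norm at most $C\theta^{-1/2}$. This proves a). Since $\omega\le1-\rho$, the $N$-norm is equivalent to the Euclidean one with a constant depending only on $\rho$. This proves b).

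Fix $s_0$ and let $\Phi=q\big(\Gamma-(s_0,\gamma(s_0))\big)-2\theta$. Then $\Box\Phi=0$, and $\Phi\le0$ at $\theta=0$. Also $\Phi\to-\infty$ as $|s|\to\infty$, locally uniformly in $\theta$. Hence $\Phi\le0$. At $s=s_0$ this reads $|Z(s_0,\theta)-\gamma(s_0)|^2\le2\theta$, which gives c). Finally, d) follows from the scalar maximum principle, applied to $Z_3$ and to each component of $\partial_\theta(Z-g)=A\,\partial_s^2(Z-g)+Ag''$ in an arbitrary direction.
\end{proof}

\subsection{The recovery sequence}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
\emph{Step 0: reduction.} Let $\pi$ be the nearest point projection onto $\partial\Omega$, and let $d$ be the distance to $\partial\Omega$. We may assume that $y$ is smooth on $\R^2$ with bounded second derivatives, that $|\nabla y|\le\Lambda<1$, and that $y=g\circ\pi$ near $\partial\Omega$.

Indeed, extend $y\in\mathcal S$ by $g$, and replace it by $(1-\alpha)y+\alpha g$ with $\alpha$ small. Its Lipschitz constant is then less than $1$. Next replace it by $\chi_0(d)\,g\circ\pi+(1-\chi_0(d))y$. Here $\chi_0$ is a logarithmic cutoff, equal to $1$ near $0$, with small support and with $|d\,\chi_0'(d)|$ small. Since $|y-g\circ\pi|\le d$, the Lipschitz constant stays below $1$. Finally, mollify away from $\partial\Omega$. These changes are uniformly small and preserve $y_3\ge0$.

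From now on constants may depend on $\Omega$, $W$, $g$, $b$ and $y$. Fix $M\ge2$. We will construct admissible deformations that converge to $y$ and satisfy
\begin{equation}\label{goal}
\limsup_{h\to0}h^{-1}\mathcal E^h(u^h)\le\Psi+C/M .
\end{equation}
A diagonal argument in $L^2$, together with Theorem \ref{thm:lower}, then proves the theorem.

We use parameters
\[
M\ll\ell\ll D\ll L\ll1/h ,
\]
each chosen large in terms of the preceding ones. In particular, on $\mathcal C_{3D}$ we may compute $E_0$ in the flat coordinates $(s,t)$, up to a constant factor and an error $o(P)$ as $h\to0$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Let $y_h(x')=h^{-1}y(hx')$.

\emph{Step 1: the boundary layer.} Choose a deformation $v$ of $\mathcal C_{3D}\times(0,1)$ with boundary values $v_0$ and $E(v;\mathcal C_{3D})\le\Psi^h_{3D}/h+1$. Its restriction to $\mathcal C_D$ has energy at least $\Psi^h_D/h$. So by Proposition \ref{prop:layer}, for small $h$,
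\begin{equation}\label{tail}
E(v;\mathcal C_{3D}\setminus\mathcal C_D)\le\omega_DP,\qquad\omega_D=\frac{\Psi_{3D}-\Psi_D}{\mathcal H^1(\partial\Omega)}+\frac1D .
\end{equation}
Lemma \ref{lem:finite} gives $\Psi<\infty$, so $\omega_D\to0$ as $D\to\infty$. Put $\epsilon=\omega_D/D$.

We also need to know that the energy of $v$ does not cluster. We use the usual hole-filling argument. Let $I_0$ be an interval of length $D$, and let $I_k$ be its $kD$-neighbourhood. Let $S_k$ be the integral of $|\nabla v|^2$ over $I_k\times(0,3D)\times(0,1)$. Compare $v$ with the map that equals $v_0$ over $I_k$, equals $v$ outside $I_{k+1}$, and interpolates linearly in between. Almost minimality and Poincar\'e's inequality in $t$ give
\[
S_k\le C(S_{k+1}-S_k)+C(k+1)D^2 .
\]
Thus $S_k\le\vartheta S_{k+1}+C(k+1)D^2$ with $\vartheta<1$. We iterate up to $k=\lfloor P/(4D)\rfloor$ and use $S_k\le CPD$. For small $h$ this gives
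\begin{equation}\label{equi}
S_0\le CD^2 .
\end{equation}

\emph{Step 2: contraction of a good curve.} Let $r(s,t)$ be a mollification of $\partial_s\bar v$ with radius $1$, and let
\[
f(t)=\av\big(|\partial_s\bar v-r|^2+|\nabla r|^2+(|r|-1)^2\big)(\cdot,t).
\]
Apply \eqref{rigidity} over squares of side $3$. On each of them, $\partial_s\bar v$ differs from a constant unit vector by a function whose squared $L^2$ norm is controlled by the local energy. Summing and using \eqref{tail} gives $\int_{D+3}^{3D-3}f\le C\omega_D$. So there is a level $t_0\in(\frac32D,2D)$ with
\begin{equation}\label{level}
f(t_0)+\frac1\ell\int_{t_0}^{t_0+\ell}f\le C\epsilon .
\end{equation}
Let $\gamma_0=\bar v(\cdot,t_0)$. By \eqref{equi}, the mean of $|\gamma_0-g_h|^2$ over any interval of length $D$ is at most $CD^2$. So Lemma \ref{lem:shrink} applies to $\gamma_0$ and $g_h$, with constants independent of all the parameters. Let $\gamma$ be the resulting curve. Let $y^0$ be its extension by Lemma \ref{lem:flow}, with $\rho=c\sqrt\epsilon$.

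\emph{Step 3: the interior.} Write $\hat t=t-t_0$. For small $h$ we have $y_h=g_h(s)$ on $\{|\hat t|\le3L\}$. Define a smooth map on $\R^2$ by
\[
y^1=y_h+\chi(\hat t/L)\big(y^0(s,\hat t)-g_h(s)\big).
\]
In the substrate case $y^1_3\ge0$. By \eqref{shrink} and Lemma \ref{lem:flow} d), $|y^0-g_h|\le CD$ on $\{|\hat t|\le2L\}$ for small $h$. So the derivative of the cutoff adds at most $CD/L$ to a convex combination of $\nabla y^0$ and $\nabla y_h$. By Lemma \ref{lem:flow} b), for large $L$ and small $h$ the metric of $y^1$ satisfies $G\ge\rho_1\Id$ on $\R^2$. Here $\rho_1>0$ is independent of $L$ and $h$.

Lemma \ref{lem:flow} a) and \eqref{II} give $|\nabla^2y^0|\le C/(\ell+|\hat t|)$. On $\{|\hat t|\le2L\}$, passing from $(s,t)$ to Cartesian coordinates changes the first and second derivatives by a rotation and an error $O(hL)$. Using \eqref{II} again, we obtain for $y^1$ and small $h$
\[
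\begin{aligned}
&G\ge\tfrac12dt^2\ \text{ and }\ |\II|\le C/(\ell+|\hat t|)&&\text{if }|\hat t|\le L,\\
&|\II|\le C(\rho_1)/L&&\text{if }L\le|\hat t|\le2L,\\
&|\II|\le Ch&&\text{if }|\hat t|\ge2L .
\end{aligned}
\]
Choose a small constant $c_1$, and then a small $c_2<c_1$ depending on $\rho_1$. Then
\[
m=\min\big\{c_1(\ell+|\hat t|),\ c_2\max(L,|\hat t|),\ h^{-9/10}\big\}
\]
is a scale function for $y^1$. For the Lipschitz condition, note that the first entry can be the smallest only where $|\hat t|<L$. By the order of the parameters, $m\ge c_1\ell\ge m_*$.

Let $w$ be the deformation and $z$ the $1$-Lipschitz map that Proposition \ref{prop:fold} provides for $y^1$. The set $\Omega_h^+$ has diameter at most $C/h$. For $\tau\le C/h$, the set $\{|\hat t|<\tau\}$ has area at most $CP\tau$. Hence
\begin{equation}\label{interior}
E_0(w;\Omega_h)\le CP\big(\ell^{-1/4}+c_2^{-5/4}L^{-1/4}\big)+Ch^{-2}h^{9/8}\le CP\ell^{-1/4}.
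\end{equation}
For $U=\{0<\hat t<\ell\}$ we have $U^+\subset\{|\hat t|<2\ell\}$, because $G\ge\frac12dt^2$ and $c_1$ is small. So $\int_U|\bar w-z|^2\le CP\ell^{3/4}$. Together with \eqref{level}, this gives a level $t_1\in(t_0,t_0+\ell)$ with
\begin{equation}\label{level1}
\av|\bar w-z|^2(\cdot,t_1)\le C\ell^{-1/4},\qquad f(t_1)\le C\epsilon .
\end{equation}

\emph{Step 4: matching the traces.} Let $z_1=z(\cdot,t_1)$. We split $\bar v(\cdot,t_1)-z_1=d_1+d_2$, where
\[
d_1=\gamma_0-\gamma,\qquad d_2=\big(\bar v(\cdot,t_1)-\gamma_0\big)+(\gamma-z_1).
\]
The term $d_1$ is controlled by \eqref{shrink}. We claim that
\begin{equation}\label{d2}
\av|d_2|^2\le C\ell^2,\qquad\av|d_2'|^2\le C\ell^2\sqrt\epsilon .
\end{equation}
Integrating $\partial_t\bar v$ and $\partial_tr$ from $t_0$ to $t_1$, and using \eqref{tail}, \eqref{level} and \eqref{level1}, we get
\[
\av|\bar v(\cdot,t_1)-\gamma_0|^2\le C\ell^2,\qquad\av|\partial_s\bar v(\cdot,t_1)-\gamma_0'|^2\le C\ell^2\epsilon .
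\]
Next, $|z_1-\gamma|\le C\ell$, by Lemma \ref{lem:flow} c) and $|z-y^1|\le m$. To compare the derivatives we use that $\gamma$ is nearly taut. Let $r_0=r(\cdot,t_0)$. The means of $|r_0-\gamma'|^2$, $|r_0'|^2$ and $(|r_0|-1)^2$ are at most $C\epsilon$, and $|z_1'|\le1+ChD$. An integration by parts gives
\[
\av|z_1'-r_0|^2=\av\big(|z_1'|^2-|r_0|^2+2(r_0-\gamma')\cdot r_0+2(z_1-\gamma)\cdot r_0'\big)\le C\ell\sqrt\epsilon .
\]
This proves \eqref{d2}.

We spread the two mismatches over different depths:
\[
\varphi(s,t)=\chi\Big(\frac{8(t-t_1)}D\Big)d_1(s)+\chi\Big(\frac{t-t_1}{\ell^3}\Big)d_2(s).
\]
This map is supported in $\mathcal C_{3D}\setminus\mathcal C_D$. Since $D\epsilon=\omega_D\to0$, for large $D$ we have
\begin{equation}\label{corrector}
\int|\nabla\varphi|^2\le CP\big(D\epsilon+\ell^{-1}+\ell^5\sqrt\epsilon\big)\le CP/\ell .
\end{equation}
Define
\[
u^+=w+\big(\varphi_1,\varphi_2,\max(\varphi_3,0)\big),\qquad u^-=v+\big(0,0,\max(-\varphi_3,0)\big).
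\]
Neither correction lowers the third component, and $u^-=v$ over $\mathcal C_D$. At $t=t_1$ we have $\bar u^+-\bar u^-=\bar w-z$. By \eqref{tail}, \eqref{interior}, \eqref{level1} and \eqref{corrector},
\begin{equation}\label{both}
E_0(u^+;\Omega_h)+E_0(u^-;\mathcal C_{3D}\setminus\mathcal C_D)+\int_0^P|\bar u^+-\bar u^-|^2(s,t_1)\,ds\le CP\ell^{-1/4}.
\end{equation}

\emph{Step 5: conclusion.} Let $u=u^-$ for $t<t_1-M$ and $u=u^+$ for $t>t_1+M$. In between, use Lemma \ref{lem:glue}. In the substrate case the result satisfies $u_3\ge-CM$ in this strip and $u_3\ge0$ elsewhere. We then add $CM\chi((t-t_1)/\ell)\,e_3$, which restores the constraint and has Dirichlet energy at most $CPM^2/\ell$.

The map $u$ equals $v$ over $\mathcal C_D$, so it is admissible. By Lemma \ref{lem:glue} and \eqref{both}, for large $\ell$,
\[
E(u;\Omega_h)\le E(v;\mathcal C_D)+\big(C/M+C_M\ell^{-1/4}\big)P\le\Psi^h_{3D}/h+1+CP/M .
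\]
Multiply by $h$ and use Proposition \ref{prop:layer}. Since $\Psi_{3D}\le\Psi$, we obtain \eqref{goal}.

For $\hat t>2L$ we have $u=w$ and $|u-y_h|\le Cm\le Ch^{-9/10}$. In the original variables this says $|y^h-y|\le Ch^{1/10}$ outside a layer of width $O(h)$. The energy bounds $y^h$ in $W^{1,2}$, so $y^h\rightharpoonup y$.
\end{proof}

\section{Concentration of the energy at scale $h$}

It remains to see what the $\Gamma$-limit says about almost minimizers.

\begin{proof}[Proof of Corollary \ref{cor}]
The set $\mathcal S$ contains $g$. So Theorems \ref{thm:lower} and \ref{thm:upper} give $h^{-1}\inf\mathcal E^h\to\Psi$.

Suppose that $h^{-1}\mathcal E^h(u^h)\to\Psi$. The layer of depth $Dh$ has $\nu^h$-measure at least $\Psi_D^h$. By Proposition \ref{prop:layer}, its complement has measure at most $\Psi-\Psi_D+o(1)$. This is the second claim in \eqref{conc}.

Let $\nu$ be a weak-$*$ limit point of $\nu^h$ on $\overline\Omega$. In the proof of \eqref{lowerlayer} we may sum only over the boxes that lie over a given closed arc $I\subset\partial\Omega$. Letting $L\to\infty$ and then $D\to\infty$, we get $\nu(I)\ge\int_I\psi\,d\mathcal H^1$. So $\nu\ge\psi\,\mathcal H^1|_{\partial\Omega}$. Both measures have mass $\Psi$, and therefore they are equal.

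Finally, let $W$ be frame indifferent and isotropic, and take the data \eqref{blister}. In \eqref{cell} we have $a=(1-\delta)Re_1$ and $W(\nabla v\,R^T)=W(R^T\nabla v)$. The substitution $v\mapsto R^Tv$ keeps the third component and turns the datum into $(1-\delta)se_1+x_3e_3$. The resulting cell problem involves neither $x'$ nor $\Omega$. So $\psi$ is a constant $\psi_0$, which is positive and finite by Lemma \ref{lem:finite}. This gives \eqref{perimeter}.
\end{proof}

\end{document}
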